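# Static vacuum metrics near Schwarzschild realize the Bartnik mass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every static vacuum metric close to an exterior region of a Schwarzschild manifold of mass $m\ge0$ is the unique minimizer of the ADM mass among all outer-minimizing extensions of its boundary data. The competitors are not assumed to be close to anything. This proves Bartnik's mass minimization conjecture on an open set of boundary data, containing every Schwarzschild coordinate sphere outside the horizon. Near these spheres the quasi-local energy with static reference, minimized over the references, equals the Bartnik mass. We also determine the Bartnik mass of small geodesic spheres to fifth order.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded domain containing the origin, with smooth connected boundary $\Sigma$, and let $E=\mathbb R^3\setminus\Omega$. *Bartnik data* $(\sigma,H)$ consist of a smooth metric and a smooth function on $\Sigma$. An *extension* is a smooth asymptotically flat metric $g$ on $E$ with
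$$R_g\ge0,\qquad g|_{T\Sigma}=\sigma,\qquad H_g\le H .$$
Normals point toward infinity. Asymptotic flatness means that $R_g\in L^1$ and that, in some chart at infinity, $g$ differs from the Euclidean metric $I$ by $O_2(r^{-\tau})$ with $\tau>1/2$.

Write $\mathfrak m(g)$ for the ADM mass and $A(g)$ for the infimum of the areas of surfaces enclosing $\Sigma$. The extension is *outer-minimizing* if $A(g)=|\Sigma|$. The Bartnik mass [7], with Bray's non-degeneracy condition [9], is
$$m_B(\sigma,H)=\inf\{\mathfrak m(g): g\text{ is an outer-minimizing extension of }(\sigma,H)\}.$$
A pair $(\bar g,V)$ is *static vacuum* if $\nabla^2V=V\,\mathrm{Ric}$ and $\Delta V=0$. Bartnik conjectured that the infimum is attained by a unique extension, which is static vacuum [7, 8].

### Previous results

Suppose that a static reference $(\bar g,V)$ induces the data $(\sigma,\bar H)$. Adding its mass to the quasi-local energy of Chen, Wang, Wang and Yau [12] gives
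$$\mathcal M(\bar g,V;H)=\mathfrak m(\bar g)+\frac1{8\pi}\int_\Sigma V(\bar H-H).$$
Building on Shi and Tam [27], Lu and Miao [22] proved a quasi-local Penrose inequality for $\mathcal M$ with Schwarzschild references. Chen [11] treated spherically symmetric static references. These proofs construct an extension of mass at most $\mathcal M$, so they bound $m_B$ from above. Whether a static reference gives the best possible bound is Bartnik's question. The following is known about it.

- A minimizer is static (Corvino [13], Anderson–Jauregui [5]), but for some data no minimizer exists [5].
- Static extensions exist near the Euclidean round sphere (Miao [26], Anderson [4]), near other Euclidean surfaces (An–Huang [2, 3]), and near all Schwarzschild spheres (Alexakis–An–Ellithy–Huang [1]).
- An and Huang [3] recently proved that strictly stable static metrics, including those near a Euclidean exterior, are *local* minimizers. They minimize among extensions in a small $C^{2,\alpha}_{-q}$ neighborhood.
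- To my knowledge, a global minimizer was known only for data realized exactly in Euclidean space or in Schwarzschild, by the positive mass theorem and the Penrose inequality [9, 20]. The value of $m_B$ is also known for stable horizons [23].

### New results

Let $g_m=(1+\frac m{2r})^4I$ and $V_m=(1-\frac m{2r})/(1+\frac m{2r})$. Put $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\|v\|_{C^k_{-q}}=\sum_{j\le k}\sup\langle x\rangle^{q+j}|\partial^jv|$.

**Theorem 1.** *Fix $m\ge0$, $q\in(\frac12,1)$ and $\Omega\supset\{r\le m/2\}$. There is $\varepsilon_0>0$ with the following property. Let $(\bar g,V)$ be a smooth static vacuum pair on $E$ with*
$$\|\bar g-g_m\|_{C^{10}_{-q}}+\|V-V_m\|_{C^{10}_{-q}}<\varepsilon_0. \tag{1.1}$$
*Then every outer-minimizing extension $g$ of the Bartnik data of $\bar g$ satisfies*
$$\mathfrak m(g)\ge\mathfrak m(\bar g).$$
*Equality holds only if $g$ is isometric to $\bar g$ by a diffeomorphism fixing $\Sigma$ pointwise.*

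*If $m=0$, "outer-minimizing" can be weakened to $A(g)\ge a$ for any fixed $a>0$, with $\varepsilon_0$ depending on $a$.*

**Theorem 2.** *Let $(\sigma_0,H_0)$ be the data of either*

1. *a coordinate sphere outside the horizon in a Schwarzschild manifold of mass $m\ge0$, or*
2. *a strictly star-shaped surface in $\mathbb R^3$ with positive mean curvature.*

*For all $(\sigma,H)$ in a $C^{11}$ neighborhood of $(\sigma_0,H_0)$, the Bartnik mass is attained. The minimizer is unique up to isometry and is static vacuum.*

**Theorem 3.** *Let $\Sigma=\{r=r_0\}$ with $r_0>m/2$, and let $\varepsilon_0$ be small. Call a static vacuum pair a reference for $\sigma$ if it satisfies (1.1) and induces $\sigma$.*

*(a) For every reference and every $H>0$, we have $m_B(\sigma,H)\le\mathcal M(\bar g,V;H)$. Suppose also that $(\sigma,H)$ are the outer boundary data of a compact, connected, orientable 3-manifold with $R\ge0$, whose remaining boundary $\Sigma_h$ is minimal and which contains no other closed minimal surface. Then*
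$$\sqrt{|\Sigma_h|/16\pi}\le m_B(\sigma,H)\le\mathcal M(\bar g,V;H).$$

*(b) For $(\sigma,H)$ near the Schwarzschild data,*
$$m_B(\sigma,H)=\min_{\text{references}}\mathcal M(\bar g,V;H).$$

Part (a) follows the method of [11, 22, 27]. The new point is (b): once non-symmetric references are allowed, that method is optimal.

**Corollary 4.** *(a) The geodesic sphere of radius $r$ about a point of a smooth Riemannian 3-manifold has*
$$m_B=\frac{R}{12}r^3+\Big(\frac{|\mathrm{Ric}|^2}{72}-\frac{5R^2}{432}+\frac{\Delta R}{120}\Big)r^5+O(r^6).$$

*(b) In any asymptotically flat static vacuum end with $V\to1$, all sufficiently large spheres of a harmonic chart have Bartnik mass exactly equal to the ADM mass.*

The upper bound in (a) is due to Wiygul [29]; see also [18].

The results are perturbative in the boundary data, and all extensions are time-symmetric and live on $E$.

### Method

Almost minimizers need not be $C^0$-close to $\bar g$. They can contain deep wells and small black holes. So a Taylor expansion of the mass does not apply to them directly.

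We fill in $\Omega$ and make a conformal change to small mass. We then use the harmonic coordinates of Bray–Kazaras–Khuri–Stern [10] and, following Dong and Song [15], isolate a bad set. We measure the distance $D$ from $\bar g$ itself rather than from the model, and show that the bad set produces errors $o(D^2)$ and one flux term. A Witten spinor shows that this flux is positive even when weighted by the static potential. The rest converges to the second variation at Schwarzschild, which is positive by the Penrose inequality and unique continuation.

Splitting a variation into a weak and a concentrating part is familiar from the theory of strong local minimizers [17]. The conformal variations in Section 3 are in the spirit of [9, 14].

## 2. Tools

We write $\dot H^1$ for the completion of compactly supported functions in the norm $\|\nabla v\|_2$.

A metric with a *corner* is smooth on both sides of a closed surface, and both sides induce the same metric on it. Its scalar curvature is the measure $\mathcal R=R\,dv+2(H_{\rm in}-H_{\rm out})\,dA$. Miao's mollifications [25] converge in $W^{1,p}_{\rm loc}$ for all $p<\infty$, and their scalar curvatures converge weakly to $\mathcal R$. Hence the divergence-form identities below hold across a corner, also in $W^{2,p}$ coordinates. Corners are allowed in (F1)–(F3).

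**(F1)** (Huisken–Ilmanen [20].) Let $g$ be asymptotically flat on the complement of a ball, with $\mathcal R\ge0$, boundary mean curvature at most $h\ge0$, and enclosing area $A$. Then
$$\mathfrak m(g)\ge\sqrt{A/16\pi}\,\big(1-h^2A/16\pi\big).$$
Indeed, the minimizing hull of the boundary has connected $C^{1,1}$ boundary with area $A$ and $0\le H\le h$, and its Hawking mass is at most $\mathfrak m(g)$. Corners and slow decay are handled by [25] and the Schoen–Yau density theorem, which change $\mathfrak m$, $A$ and $h$ arbitrarily little.

**(F2)** ([10]; with corners, [19].) Let $(N,\gamma)$ be asymptotically flat and diffeomorphic to $\mathbb R^3$. There are harmonic functions $u^1,u^2,u^3\in W^{2,p}_{\rm loc}$ asymptotic to the coordinates. They form an asymptotically flat chart near infinity, and
$$16\pi\mathfrak m(\gamma)\ge\int\mathcal E\,dv+\int\omega\,\mathcal R,\qquad \mathcal E=\frac13\sum_a\frac{|\nabla^2u^a|^2}{|\nabla u^a|},\quad \omega=\frac13\sum_a|\nabla u^a|.$$

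**(F3)** (Witten [28]; with corners, [21, 27].) If also $\mathcal R\ge0$, there is a harmonic spinor $s\in W^{1,p}_{\rm loc}$ asymptotic to any constant unit spinor. With $f=|s|^2$,
$$f\le1,\qquad \Delta f\ge2|\nabla s|^2\ \text{ as measures},\qquad \int|\nabla s|^2\le4\pi\mathfrak m(\gamma).$$

**(F4)** (Friesecke–James–Müller [16].) For $U\in H^1(\Omega;\mathbb R^3)$ there is $O\in SO(3)$ with $\|\partial U-O\|_2\le C\|\operatorname{dist}(\partial U,SO(3))\|_2$. The constant is uniform over uniformly bi-Lipschitz domains.

We also need two local identities. For a metric $\gamma$ in coordinates $y$, put $G^{ab}=\sqrt{\det\gamma}\,\gamma^{ab}$. The matrix $G$ determines $\gamma$, and the coordinates are harmonic exactly when $\partial_aG^{ab}=0$. Put $\omega(G)=\frac13\sum_a|\nabla y^a|$.

**Lemma 2.1.** *There are expressions $\mathcal A$, linear in $\partial G$, and $\mathcal B=\mathcal B_G(\partial G)$, quadratic in $\partial G$, with coefficients smooth in $G$, such that*
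$$\omega R_\gamma\,dv_\gamma=(\partial_a\mathcal A^a-\mathcal B)\,dy. \tag{2.1}$$
*If $\partial_aG^{ab}=0$, then $\mathcal B\,dy=\mathcal E\,dv$, and $\mathcal B\ge c|\partial G|^2$ for $G$ near $I$. Moreover*
$$\mathcal A^a=\partial_b\gamma_{ab}-\partial_a\gamma_{bb}+\partial_bc^{ab}+O(|G-I||\partial G|), \tag{2.2}$$
*where $c^{ab}$ is antisymmetric and linear in $\gamma-I$. In particular, the flux of $\mathcal A$ at infinity is $16\pi\mathfrak m(\gamma)$.*

*Proof.* Let $u=y^a$, and let $\kappa$ be the Gauss curvature of its level sets. The Bochner and Gauss equations give
$$|\nabla u|R=2\operatorname{div}\Big(\nabla|\nabla u|-\Delta u\frac{\nabla u}{|\nabla u|}\Big)+2|\nabla u|\kappa-\frac{|\nabla^2u|^2-(\Delta u)^2}{|\nabla u|}.$$
Here $|\nabla u|\kappa\,dv=\pm d(du\wedge\varpi)$, where $\varpi$ is the connection form of the level sets in their Gram–Schmidt frame. Averaging over $a$ gives (2.1). The lower bound for $\mathcal B$ holds because $(\nabla^2y^a)_{bc}=-\Gamma^a_{bc}$.

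Now linearize at $I$. The difference between $\mathcal A^a$ and the ADM integrand has the form $\partial_bc^{ab}(h)$. By (2.1), it is divergence free for every variation $h$. So $c$ is antisymmetric. ∎

In the Gram–Schmidt frame of the coordinates, a spinor is a quaternion-valued function $\mathsf s$, defined up to sign. Vectors act by left multiplication by the imaginary units $\mathbf q_a$. Put $z=(G,\mathsf s)$ and $z_0=(I,1)$.

**Lemma 2.2.** *If the spinor is harmonic and $z$ is near $z_0$, then*
$$\mathcal A^a=2G^{ab}\partial_bf+\partial_b\tilde c^{ab}+O(|z-z_0||\partial z|),$$
*where $\tilde c^{ab}$ is an antisymmetric smooth function of $z$.*

*Proof.* The vector fields $X_a=\mathsf s\,\mathbf q_a\,\mathsf s^*$ are orthogonal and have length $f$. They satisfy $\langle X_a,v\rangle=\operatorname{Re}\langle v\cdot s,s\,\mathbf q_a\rangle$, so the Dirac equation makes them divergence free. Thus $Y_a^b=\sqrt{\det\gamma}\,X_a^b$ satisfies
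$$\partial_bY^b_a=0,\qquad \sum_cY_c^aY_c^b=f^2\det\gamma\;\gamma^{ab},$$
and $Y=I$ at $z_0$. Take the divergence of the second identity. Modulo $O(|z-z_0||\partial z|)$,
$$\partial_b\gamma_{ab}-\partial_a\gamma_{bb}=2\partial_af-\partial_b(Y^a_b+Y^b_a)=2\partial_af-\partial_b(Y^a_b-Y^b_a).$$
Combine this with (2.2). ∎

## 3. Reduction to small mass

Sections 3–8 prove Theorem 1. Take static pairs $(\bar g_i,V_i)\to(g_m,V_m)$ in $C^{10}_{-q}$ and extensions $g_i$ as in the theorem, with
$$\mathfrak m(g_i)\le\mathfrak m(\bar g_i)=m+o(1). \tag{3.1}$$
It suffices to show that $g_i$ is isometric to $\bar g_i$, fixing $\Sigma$, for some $i$.

We drop the index and pass to subsequences freely. Constants $c,C>0$ do not depend on $i$, and limits are taken as $i\to\infty$. The decay of $g$ at infinity is not uniform in $i$. We use it only for fixed $i$, mainly to evaluate boundary terms. In all cases $A(g)\ge a$ for a fixed $a>0$.

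If $m>0$, let $K=\{r\le m/2\}$. Choose a smooth positive radial superharmonic function $\psi_0$ equal to $1+m/2r$ for $r\ge m/4$. If $m=0$, let $K\subset\Omega$ be a small closed ball about the origin and let $\psi_0=1$. Put
$$g_0=\psi_0^4I,\qquad \phi_0=1/\psi_0,\qquad V_0=(2-\psi_0)/\psi_0.$$
The scalar curvature $R_0$ of $g_0$ is nonnegative and supported in $K$, and $(g_0,V_0)=(g_m,V_m)$ outside $K$. Fix concentric balls $K\Subset B_1\Subset B_2\Subset\Omega$.

Extend $(\bar g,V)$ smoothly to $\mathbb R^3$ so that it converges to $(g_0,V_0)$ in $C^{10}_{-q}$. Its scalar curvature $\bar R$ is supported in $\overline\Omega$ and may change sign. Let $(N,g)$ be obtained by gluing $(\Omega,\bar g)$ to $(E,g)$. Then $\mathcal R_g\ge1_\Omega\bar R\,dv$.

**Lemma 3.1.** *For compactly supported $v$ on $N$,*
$$\|v\|_{L^1(\Omega)}\le C\|\nabla v\|_{L^1(N)},\qquad \|v\|_{H^1(\Omega)}\le C\|\nabla v\|_{L^2(N)}. \tag{3.2}$$
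*If $m>0$ and $[v]$ denotes the mean of $v$ over $\partial K$, then*
$$\int_{N\setminus K}|\nabla v|^2\ge(4\pi m-o(1))\,[v]^2. \tag{3.3}$$

*Proof.* By the Poincaré inequality on $\Omega$, for (3.2) it suffices to bound the right sides from below when $v$ has mean $1$ on $\Omega$. Replace $v$ by $1$ on $\Omega$. By the trace inequality, the new function has total variation at most $C\|\nabla v\|_1$. By the coarea formula, its total variation is at least $a$. This proves the first inequality. In particular, surfaces enclosing $K$ have area at least some fixed $a'>0$.

Next we remove the negative scalar curvature outside $K$. Fix $v_0$ on $\Omega\setminus K$ with $\Delta_{g_0}v_0=-1$, and with $v_0=0$ and $\partial_\nu v_0>0$ on $\Sigma$. A very negative Dirichlet value on $\partial K$ achieves this. Let $g'=(1+\theta v_0)^4g$ on $\Omega\setminus K$ and $g'=g$ on $E$. If $\theta\to0$ slowly enough, then $\mathcal R_{g'}\ge0$ on $N\setminus K$ and $g'=(1+o(1))g$.

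*Case $m=0$.* Let $w$ be $g'$-harmonic with $w=1$ on $\partial K$ and $w\to0$ at infinity. Put $4\pi\mathsf c=\int|\nabla w|^2$. For $t\ge0$, the metric $\big(\frac{1+tw}{1+t}\big)^4g'$ has $\mathcal R\ge0$ and boundary mean curvature at most a fixed $h$. Its mass is
$$\frac{\mathfrak m(g)+2t\mathsf c}{(1+t)^2}\le o(1)+\frac{\mathsf c}2.$$
Its enclosing area is continuous in $t$ and is at least $a'/2$ at $t=0$. It tends to $0$ as $t\to\infty$, because $\int_{S_r}w^4\to0$ as $r\to\infty$.

Fix $0<a_1<a'/2$ with $h^2a_1\le8\pi$, and apply (F1) at a value of $t$ where the enclosing area equals $a_1$. This gives $\mathsf c\ge c$. If $v$ has mean $1$ on $\Omega$, a cutoff changes it into a function equal to $1$ on $K$ with energy at most $C\|\nabla v\|_2^2$. The second inequality in (3.2) follows.

*Case $m>0$.* Let $w>0$ be $g'$-harmonic with $\partial_\nu w=-1$ on $\partial K$ and $w\to0$ at infinity. Put $\Lambda=[w]$. Then
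$$\int|\nabla w|^2=\Lambda|\partial K|,\qquad \int\langle\nabla v,\nabla w\rangle=|\partial K|\,[v].$$
Since $|\partial K|\to16\pi m^2$, both (3.3) and (3.2) follow from $\limsup\Lambda\le4m$.

To prove this bound we may assume $\Lambda\ge4m$. Then $w/\Lambda$ is bounded in $H^1(\Omega\setminus K)$, hence in $C^1$ near $\partial K$. For fixed small $t>0$, the metric $(1+tw/\Lambda)^4g'$ has boundary mean curvature at most $o(1)$ and mass $\mathfrak m(g)+t|\partial K|/(2\pi\Lambda)$.

Its area element is at least $(1+4t\hat w)\,dA_{g'}$, where $\hat w\ge0$ is $w/\Lambda$ cut off to a fixed collar of $\partial K$. For this weighted perimeter and any bounded set $F\supset K$,
$$\operatorname{Per}(F\cap\Omega)\le\operatorname{Per}(F)+\operatorname{Per}(\Omega)-\operatorname{Per}(F\cup\Omega)\le\operatorname{Per}(F),$$
because $\Sigma$ is outer-minimizing. Project radially in $\overline\Omega$. Since $r^2\psi_0^4\ge4m^2+c(r-m/2)^2$ and $\hat w$ is uniformly Lipschitz,
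$$\operatorname{Per}(F)\ge(1-o(1))\int_{S^2}\min_{r\ge m/2}r^2\psi_0^4(1+4t\hat w)\ge16\pi m^2(1+4t-Ct^2)-o(1).$$
Now (F1) and (3.1) give $8m^2t/\Lambda\ge2mt-Ct^2-o(1)$. Let $i\to\infty$ and then $t\to0$. ∎

**Lemma 3.2.** *There is a solution of $8\Delta_g\phi=1_\Omega\bar R\phi$ with $\phi\to1$ at infinity and $c\le\phi\le C$. It converges to $\phi_0$ in $L^2(\Omega)$ and in $C^4_{\rm loc}(\Omega)$. The metric $\gamma=\phi^4g$ has $\mathcal R_\gamma\ge0$, supported in $E$, and $\mathfrak m(\gamma)\to0$.*

*Proof.* The negative part of $\bar R$ tends to zero uniformly. By (3.2), the functional
$$J(\phi)=8\int_N|\nabla\phi|^2+\int_\Omega\bar R\phi^2$$
is uniformly convex on $1+\dot H^1$. Its minimizer is positive, solves the equation, and is bounded in $H^1(\Omega)$. The conformal formulas give
$$\mathcal R_\gamma=\phi^2(\mathcal R_g-1_\Omega\bar R\,dv),\qquad 16\pi\big(\mathfrak m(g)-\mathfrak m(\gamma)\big)=J(\phi)=\int_\Omega\bar R\phi. \tag{3.4}$$
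By (F3) we have $\mathfrak m(\gamma)\ge0$, so $J(\phi)\le16\pi m+o(1)$.

If $m=0$, it follows that $\|\nabla\phi\|_2\to0$, so $\phi\to1$ in $H^1(\Omega)$ and $\mathfrak m(\gamma)\to0$. If $m>0$, then (3.3) gives
$$J(\phi)\ge\int_K\big(8|\nabla\phi|^2+R_0\phi^2\big)\,dv_{g_0}+32\pi m(1-[\phi])^2-o(1).$$
The functional on the right is uniformly convex on $H^1(K)$. On $\partial K$ we have $\phi_0=1/2$ and $\partial_\nu\phi_0=1/(8m)$. So its minimizer is $\phi_0$ and its minimum is $16\pi m$. Hence $\mathfrak m(\gamma)\to0$ and $\phi\to\phi_0$ on $K$. Unique continuation and interior estimates give the convergence on $\Omega$.

For the pointwise bounds, let $\phi'\in\dot H^1$ solve $8\Delta_g\phi'=1_{\Omega\setminus K}\bar R\phi$. The source tends to zero in $L^6(\Omega)$. Stampacchia's truncation argument, using $\|v\|_{L^6(\Omega)}\le C\|\nabla v\|_{L^2(N)}$, gives $\sup_\Omega|\phi'|\to0$. The maximum principle extends this to $N$. The function $\phi-\phi'$ is harmonic outside $K$ and converges uniformly to $\phi_0$ on $K$. Apply the maximum principle again. ∎

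Apply the same construction to $(\mathbb R^3,\bar g)$. It gives $\bar\phi$ and a scalar-flat metric $\bar\gamma=\bar\phi^4\bar g$. By weighted Schauder estimates, $\bar\gamma\to I$ and the harmonic coordinates of $\bar\gamma$ converge to the identity.

From now on we use these coordinates, denoted by $x$, on the reference. Then $(\bar g,V,\bar\phi)\to(g_0,V_0,\phi_0)$ in $C^8_{-q}$. The domain $\Omega$ now depends on $i$, through diffeomorphisms converging to the identity in $C^8$, and we suppress this dependence. Let $\bar z=(\bar G,\bar{\mathsf s})$ be formed from $\bar\gamma$ and its Witten spinor. Then
$$\varepsilon:=\|\bar z-z_0\|_{C^1_{-q}}\to0.$$
Put $\psi=1/\phi$, $\bar\psi=1/\bar\phi$ and $\mu\,dx=\frac18\bar R\bar\phi\,dv_{\bar g}$. Then
$$-\partial_a(\bar G^{ab}\partial_b\bar\psi)=\mu,\qquad -\Delta_\gamma\psi\,dv_\gamma=1_\Omega\,\mu\,(\phi/\bar\phi)\,dx. \tag{3.5}$$
Norms and volumes on $N$ now refer to $\gamma$, which is uniformly equivalent to $g$.

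## 4. The distance to the static metric

Let $U=(u^1,u^2,u^3):N\to\mathbb R^3$ be given by (F2) for $\gamma$, positively oriented at infinity. Compose it with the proper rigid motion that minimizes $\|U-x\|_{L^2(\Omega)}$. On $\Omega$ put
$$\xi=U-x,\qquad \eta=\phi-\bar\phi.$$
Then $\xi$ is $L^2(\Omega)$-orthogonal to the Euclidean Killing fields. Let $s$ be the Witten spinor with $\mathsf s\to1$ at infinity in the chart $U$.

Wherever $U$ is an orientation-preserving local diffeomorphism, use $y=U$ as coordinates and form $z=(G,\mathsf s)$. Choose the sign of $\mathsf s$ closer to $1$. Fix a small $\delta_0>0$. Let $\rho=\min(|z-z_0|,2\delta_0)$ at such points, and $\rho=2\delta_0$ elsewhere. Then $\rho$ is continuous and tends to $0$ at infinity.

The set $N_0=\{\rho<2\delta_0\}$ is immersed in $\mathbb R^3$ by $U$, possibly with several sheets. On $N_0$:

- $\partial$ and $dy$ are pulled back by $U$;
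- functions on $\mathbb R^3$ are evaluated at $y=U$;
- $|\partial z|^2\,dy$ is comparable to $(\mathcal E+|\nabla s|^2)\,dv$.

Fix a smooth $\beta:[0,\infty)\to[0,1]$ with $\beta=1$ on $[0,1]$ and $\beta=0$ on $[3/2,\infty)$. Define
$$k=G-\bar G,\qquad \zeta=\psi-\bar\psi\circ U,\qquad Z=\beta(\rho/\delta_0)(z-\bar z),\qquad D_0=\|\partial Z\|_{L^2(N_0)},$$
$$D^2=D_0^2+\int_{\{\rho>\delta_0\}}(\mathcal E+|\nabla s|^2)\,dv+\int_\Omega(|\xi|^2+\eta^2)\,dx. \tag{4.1}$$
For a function $v$ on $N_0$, let $U_*v(y)$ be the sum of its values on $U^{-1}(y)$. If the support of $v$ is closed in $N$, then $\partial U_*v=U_*\partial v$.

**Lemma 4.1.** *We have $\|Z\|_6+\|Z/\langle y\rangle\|_2\le CD_0$, and $D_0\to0$.*

*Proof.* For compactly supported $v\ge0$ on $N_0$, we have $\|v\|_{3/2}\le\|U_*v\|_{3/2}\le C\|\partial v\|_1$. Taking $v=|Z|^4$, cut off at infinity, gives the $L^6$ bound. The Hardy bound follows by integrating by parts, since $\operatorname{div}(y/\langle y\rangle^2)\ge\langle y\rangle^{-2}$.

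By (F2), (F3) and Lemma 3.2, $\|\partial z\|_{L^2(N_0)}\to0$. Write $\beta=\beta(\rho/\delta_0)$. We have
$$|\partial Z|\le C|\partial z|+\varepsilon\beta\langle y\rangle^{-1-q}. \tag{4.2}$$
So it suffices to bound $X=\int\beta^2\langle y\rangle^{-2-2q}\,dy$. Write the weight as the divergence of a radial vector field of size $O(\langle y\rangle^{-2})$. Integration by parts gives $X\le C+C\|\partial\beta\|_2X^{1/2}$. ∎

For a level $\delta$, put $\chi=\beta(\rho/\delta)$. Let $P$ be the set of points of $\{\rho\le\delta\}$ whose image under $U$ has no other preimage in $\{\rho\le\delta\}$.

**Lemma 4.2.** *If $\max(2\varepsilon,D_0)\le\delta\le\delta_0/2$, then each of the following is at most $C(D_0/\delta)^4$:*
$$|\{\delta<\rho\le\delta_0\}|,\quad \int|\partial\chi|\,dy,\quad |\{\rho\le2\delta\}\setminus P|,\quad |\mathbb R^3\setminus U(P)|,\quad \int_{N\setminus P}\frac{|\nabla U|^2}{\langle U\rangle^{3}}\,dv.$$

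*Proof.* On the first set $|Z|\ge\delta/2$, so its measure is at most $C(D_0/\delta)^6$. There $|\partial\chi|\le C(|\partial Z|+\varepsilon)/\delta$, and Cauchy–Schwarz gives the second bound.

The function $n=U_*\chi$ equals $1$ near infinity. The Sobolev inequality gives
$$\int|n-1|^{3/2}\le C\Big(\int|\partial\chi|\Big)^{3/2}\le C(D_0/\delta)^6.$$
If $y$ has $n_1\ge2$ preimages in $\{\rho\le\delta\}$, then $n_1\le2(n(y)-1)^{3/2}$. If it has none, then either $n(y)=0$ or $y\in U(\{\delta<\rho<2\delta\})$. This gives the third and fourth bounds.

Finally, test $\Delta u^a=0$ with $(1-\chi)u^a/\langle U\rangle$ and sum over $a$. The Jacobian matrix of $y/\langle y\rangle$ is at least $\langle y\rangle^{-3}I$. Hence
$$\int(1-\chi)\langle U\rangle^{-3}|\nabla U|^2\,dv\le C\int|\partial\chi|\,dy.$$
Together with the third bound, this gives the last one. ∎

**Lemma 4.3.** *We have $D\to0$, and $\rho\to0$ locally uniformly in $\Omega$. If $D=0$, then $g$ is isometric to $\bar g$, fixing $\Sigma$.*

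*Proof.* Fix $\delta$ and apply the first inequality in (3.2) to $1-\chi$. By Lemma 4.2, $\rho\to0$ in measure on $\Omega$. So $|\nabla u^a|\to1$ in measure. Since $\big|\nabla|\nabla u^a|^{1/2}\big|^2\le C\mathcal E$, the Poincaré–Sobolev inequality bounds $\nabla U$ in $L^3(\Omega)$.

Up to translations, $U$ therefore converges in $L^2(\Omega)$, and by harmonicity in $C^3_{\rm loc}(\Omega)$. The limit has differential in $SO(3)$, so it is a rigid motion. By our normalization, $\xi\to0$ in $L^2(\Omega)$. Hence $D\to0$. The spinor is bounded and harmonic, so $\rho\to0$ locally uniformly.

If $D=0$, then $Z=0$. So $\{\rho\le\delta_0\}=\{\rho\le\varepsilon\}$, and by connectedness this set is all of $N$. Thus $U$ is a proper local diffeomorphism, hence a diffeomorphism, and $\gamma=U^*\bar\gamma$. On $\Omega$ we have $U=x$ and $\psi=\bar\psi$. On $E$ the maximum principle gives $\psi=\bar\psi\circ U$. So $g=U^*\bar g$. ∎

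**From now on assume $D>0$.** We will show that the right side of (4.1) is $o(D^2)$, which is a contradiction.

Let $\theta=\max(\varepsilon^{1/2},D^{1/8},\sup_{B_2}\rho)$, so $\theta\to0$. The number of dyadic levels in $[\theta,\theta^{1/2}]$ tends to infinity. So we can choose $\delta$ in this interval with $\int_{\{\delta<\rho<2\delta\}}|\partial Z|^2=o(D^2)$. Fix this $\delta$ and the corresponding $\chi$ and $P$. Then $\delta\to0$, $\varepsilon/\delta\to0$, and $\rho\le\delta$ on $B_2$. Moreover,
$$\text{every quantity in Lemma 4.2 is }O(D^3), \tag{4.3}$$
$$\int_{\{\delta<\rho<2\delta\}}|\partial z|^2\,dy=o(D^2),\qquad \int_{\{\rho>\delta\}}|\nabla s|^2\,dv=O(D^2). \tag{4.4}$$

We use two consequences repeatedly. If $|\partial F|\le C\langle y\rangle^{-1-q}$, then, since $2+2q>3$,
$$\int_{N\setminus P}|\nabla(F\circ U)|^2\,dv=O(D^3). \tag{4.5}$$
If $Y$ is a $C^1$ vector field with $|Y|\le C\langle y\rangle^{-1-q}$, and $v$ is $\zeta$ or a component of $k$, then
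$$\int\chi\,Y\cdot\partial v\,dy=-\int\chi\,v\operatorname{div}Y\,dy+O(D^3). \tag{4.6}$$
Here $v$ is uniformly bounded, and the term at infinity vanishes because both decay rates exceed $1/2$.

## 5. The rescaled limit

Let $\ell=\operatorname{dist}(\cdot,\Sigma)$ on $\Omega$, and let $\Omega_D=\{\ell>D^{1/3}\}$. The functions $\eta$ and $\phi U-\bar\phi x=\phi\xi+\eta x$ solve $8\Delta_{\bar g}v=\bar Rv$ in $\Omega$ and have $L^2$ norm $O(D)$. Interior estimates give
$$|\partial_x^j\xi|+|\partial_x^j\eta|\le CD\,\ell^{-3/2-j}\quad\text{on }\Omega_D,\qquad 0\le j\le3. \tag{5.1}$$
In particular, $|\xi|\le CD^{1/2}\ll\ell$ and $|\partial_x\xi|\le CD^{1/6}$ on $\Omega_D$. So $k$ is defined there.

Call a sequence $F$ of functions on $\mathbb R^3$ a *source* if it is supported in $\overline\Omega$ and converges in $C^6$ to a limit supported in $K$. For example, $\mu$ is a source. By Taylor's theorem,
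$$|\partial^jF|\le o(1)\,\ell^{6-j}\quad\text{on }\Omega\setminus K,\qquad j\le2. \tag{5.2}$$

**Lemma 5.1.** *If $F$ is a source and $v$ is uniformly bounded on $\operatorname{supp}\chi\cup\Omega_D$, then*
$$\int\chi Fv\,dy=\int_{\Omega_D}F(U)\,v\,\det\partial_xU\,dx+o(D^2).$$

*Proof.* The last bound in Lemma 4.2 gives $|\Omega_D\setminus P|=O(D^3)$. So, up to $O(D^3)$, the two integrals differ by an integral over $P\setminus\Omega_D$.

By degree theory, $U(\Omega_D)\supset\Omega':=\{\ell>2D^{1/3}\}$. Since $U$ is injective on $P$, the set $U(P\setminus\Omega_D)\cap\Omega'$ lies in $U(\Omega_D\setminus P)$, which has measure $O(D^3)$. Outside $\Omega'$ we have $|F|=o(D^2)$ by (5.2). ∎

**Lemma 5.2.** *We have $\|\nabla\zeta\|_{L^2(N)}+\|\xi\|_{H^1(\Omega)}\le CD$.*

*Proof.* By (4.5), Lemma 4.1, (4.6) and (3.5),
$$\int_N\langle\nabla(\bar\psi\circ U),\nabla\zeta\rangle=\int\chi\mu\zeta\,dy+O\big(D\|\nabla\zeta\|_2+D^3\big).$$
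Test the second equation of (3.5) with $\zeta$, subtract, and use Lemma 5.1. This gives
$$\|\nabla\zeta\|_2^2=\int_{\Omega_D}\big(\mu\phi/\bar\phi-\mu(U)\det\partial_xU\big)\zeta\,dx+O\big(D\|\nabla\zeta\|_2+D^2\big).$$
On $\Omega$ we have $|\zeta|\le C(|\xi|+|\eta|)$. So the integral is $O(D^2)$ by (5.1) and (5.2). This proves the first bound.

For the second, let $\Omega^b=\Omega\cap\{\rho>\delta_0\}$. Applying (3.2) to $1-\chi$ gives $|\Omega^b|=O(D^3)$. On $\Omega$, the function $(|\nabla u^a|^{1/2}-2)_+$ vanishes outside $\Omega^b$, and its gradient is $O(D)$ in $L^2$. So it is $O(D)$ in $L^6$. Hence
$$\int_{\Omega^b}(1+|\partial_xU|^2)\,dx=O(D^3).$$

On $\Omega\setminus\Omega^b$, the matrix $\partial_xU$ is bounded and has positive determinant. Comparing the expressions for $\gamma$ in the coordinates $x$ and $y$ gives
$$(\partial_xU)^T\bar\gamma(x)\,\partial_xU-\bar\gamma(x)=O(|k|+|\xi|+|\eta|).$$
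Since $\bar\gamma=I+O(\varepsilon)$, it follows that
$$\operatorname{dist}(\partial_xU,SO(3))\le C(|Z|+|\xi|+|\eta|)+C\varepsilon|\partial_x\xi|.$$
By (F4), there is a rotation $O$ with $\|\partial_xU-O\|_2\le CD+C\varepsilon\|\partial_x\xi\|_2$. The Poincaré inequality gives $|O-I|\le C(\|\xi\|_2+\|\partial_xU-O\|_2)$. Absorbing the $\varepsilon$ term finishes the proof. ∎

We regard functions on $P$ as functions on $\mathbb R^3$ that vanish outside $U(P)$. A variation $(k,\zeta)$ of $(G,\psi)$ at $(I,\psi_0)$ induces the variations
$$\dot\gamma=(\operatorname{tr}k)I-k,\qquad \dot g=\psi_0^4\dot\gamma+4\psi_0^3\zeta I.$$

**Lemma 5.3.** *There are $k_\infty,\zeta_\infty\in\dot H^1(\mathbb R^3)$ and smooth $\xi_\infty,\eta_\infty$ on $\Omega$ with the following properties.*

*(a) $1_P(\partial k,\partial\zeta)/D\rightharpoonup(\partial k_\infty,\partial\zeta_\infty)$ in $L^2$, and $1_Pk/D\to k_\infty$ in $L^2_{\rm loc}$.*

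*(b) On $\Omega$, $(\xi,\eta,k,\zeta)/D\to(\xi_\infty,\eta_\infty,k_\infty,\zeta_\infty)$ in $C^1_{\rm loc}$. The pair $(\xi,\zeta)/D$ also converges in $L^2(\Omega)$.*

*(c) The field $\xi_\infty$ is orthogonal to the Killing fields, and*
$$\partial_ak_\infty^{ab}=0\ \text{ on }\mathbb R^3,\qquad \Delta\zeta_\infty+k_\infty^{ab}\partial_a\partial_b\psi_0=0\ \text{ on }\mathbb R^3\setminus K, \tag{5.3}$$
$$\dot g_\infty+\mathcal L_{\xi_\infty}g_0=0,\qquad \eta_\infty=-\phi_0^2(\zeta_\infty+\xi_\infty\cdot\partial\psi_0)\quad\text{on }\Omega. \tag{5.4}$$

*Proof.* Let $v=k$ or $v=\zeta$. By (4.3), the gradient of $U_*(\chi v)/D$ is the sum of $1_P\partial v/D$, which is bounded in $L^2$, and a term tending to zero in $L^1$. This function decays at infinity, so it is recovered from its gradient by convolution with a kernel of size $|y|^{-2}$. Hence it is bounded in $W^{1,1}_{\rm loc}$ and converges in $L^1_{\rm loc}$ to an element of $\dot H^1$. It agrees with $1_Pv/D$ outside a set of measure $o(1)$. With the $L^6$ bound of Lemma 4.1, this proves (a).

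Part (b) follows from (5.1), Lemma 5.2 and Rellich's theorem. The limits agree with those in (a) because $|\Omega_D\setminus P|\to0$. They are smooth in $\Omega$ by the elliptic equations used for (5.1).

The first equation in (5.3) is the limit of $\partial_ak^{ab}=0$. For the second, take $F\in C_c^\infty(\mathbb R^3\setminus K)$. Test the two equations (3.5) with $F$ and $F\circ U$ respectively, subtract, and divide by $D$. The part outside $P$ is negligible by (4.3) and (4.5). The right side tends to zero because $\mu\to0$ outside $K$. Finally, (5.4) is the linearization of the identities $g=\bar g$ and $\phi\psi=1$ on $\Omega$. ∎

## 6. Expansion of the mass

Define weights on $\mathbb R^3$ and a first-order Lagrangian by
$$\Phi=V\bar\psi,\qquad W=\frac{V\bar\psi^2}{\omega(\bar G)},\qquad L(G,\psi)=\partial W\cdot\mathcal A+W\mathcal B-8G(\partial\Phi,\partial\psi).$$
Let $\bar L=L(\bar G,\bar\psi)$. Suppose that $(\tilde\gamma,\tilde\psi)$ is a compactly supported smooth perturbation of $(\bar\gamma,\bar\psi)$, and put $\tilde g=\tilde\psi^4\tilde\gamma$. Then (2.1) and the conformal formulas give
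$$16\pi\mathfrak m(\bar g)=\int L(\tilde G,\tilde\psi)\,dy+\int\big(W\omega(\tilde G)-\Phi\tilde\psi\big)R_{\tilde\gamma}\,dv_{\tilde\gamma}+\int\frac\Phi{\tilde\psi}R_{\tilde g}\,dv_{\tilde g}. \tag{6.1}$$
The middle term is of second order in the perturbation, since both its factors vanish at the reference.

Write the first variation of $\int L$ at the reference as $\int(T\cdot k+\lambda\zeta)\,dy$. By (6.1), $T$ and $\lambda$ vanish on any open set where $(\bar g,V)$ is static vacuum. So they are sources in the sense of Section 5.

Outside $K$, the weight $W$ converges to $1-m^2/4r^2$. So $W\ge2c_0>0$ outside $B_1$. Define a function on $N$ by
$$W^\sharp=W\circ U\ \text{ on }B_2,\qquad W^\sharp=\max(W\circ U,c_0)\ \text{ elsewhere}.$$
It is continuous and satisfies (4.5). Since $\rho\le\delta$ on $B_2$ and $U(B_2)\supset B_1$, every point of $P$ that maps into $B_1$ lies in $B_2$. Hence $W^\sharp=W$ on $P$.

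For $w=1$ or $w=W^\sharp$, testing (2.1) with $\chi w$ gives
$$16\pi\mathfrak m(\gamma)=\int\chi w\,\omega\mathcal R_\gamma+\int\chi(\partial w\cdot\mathcal A+w\mathcal B)\,dy+\mathcal F(w),\qquad \mathcal F(w):=\int w\,\partial\chi\cdot\mathcal A\,dy. \tag{6.2}$$
The flux $\mathcal F$ measures the mass hidden in the bad set. The next lemma is the central step.

**Lemma 6.1.** $\displaystyle \mathcal F(W^\sharp)\ge c\int(1-\chi)(\mathcal E+|\nabla s|^2)\,dv-o(D^2).$

*Proof.* Insert Lemma 2.2 into $\mathcal F(w)$. On the support of $\partial\chi$ we have $|\partial\chi|\le C|\partial z|/\delta$ and $|z-z_0|\le2\delta$. So the error term contributes $o(D^2)$ by (4.4). By antisymmetry, the $\tilde c$ term equals $-\int\partial_bw\,\partial_a\chi\,\tilde c^{ab}\,dy=O(D^3)$. The remaining term is
$$2\int w\langle\nabla\chi,\nabla f\rangle\,dv=2\int(1-\chi)\big(w\,\Delta f+\langle\nabla w,\nabla f\rangle\big).$$
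Since $|\nabla f|\le2|\nabla s|$, the last product contributes $O(D^{5/2})$ by (4.4) and (4.5). Thus
$$\mathcal F(w)=2\int(1-\chi)\,w\,\Delta f+o(D^2).$$
Now $\Delta f\ge2|\nabla s|^2$, and $W^\sharp\ge c_0$ wherever $\chi<1$. Therefore
$$\mathcal F(W^\sharp)\ge c_0\mathcal F(1)-o(D^2),\qquad \mathcal F(1)\ge4\int(1-\chi)|\nabla s|^2\,dv-o(D^2).$$
Finally, comparing (6.2) for $w=1$ with (F2) gives $\mathcal F(1)\ge\int(1-\chi)\mathcal E\,dv$. ∎

By (3.4), and by (3.5) tested with $\Phi\circ U-1$,
$$16\pi\big(\mathfrak m(g)-\mathfrak m(\gamma)\big)=8\int_\Omega\mu\,\Phi(U)\frac\phi{\bar\phi}\,dx-8\int_N\langle\nabla(\Phi\circ U),\nabla\psi\rangle\,dv.$$
Add (6.2) with $w=W^\sharp$, and subtract the identity $16\pi\mathfrak m(\bar g)=\int(\bar L+8\mu\Phi)\,dy$.

Consider the contributions from outside $P$. On $N\setminus(P\cup B_2)$ we have $W^\sharp\mathcal B\ge c_0\mathcal B$. On $B_2\setminus P$, the integrand is bounded and the measure is $O(D^3)$. The terms containing $\partial W^\sharp$, $\nabla\Phi$ and $\bar L$ contribute $o(D^2)$, by (4.3), (4.5), Lemma 5.2 and Cauchy–Schwarz. Using Lemma 6.1 and (4.4), we obtain
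$$16\pi\big(\mathfrak m(g)-\mathfrak m(\bar g)\big)\ge c\,\Theta+\int_P(L-\bar L)\,dy+8\int_\Omega\mu\Big(\Phi(U)\frac\phi{\bar\phi}-\Phi\Big)dx-o(D^2), \tag{6.3}$$
where
$$\Theta=\int\chi\,\mathcal R_\gamma+\int_{N\setminus P}\mathcal E\,dv+\int_{\{\rho>\delta\}}|\nabla s|^2\,dv\ \ge0.$$

On $P$ we have $|k|\le2\delta$, so we may expand $L-\bar L=L_1+L_2+L_3$. Here $L_1$ is linear and $L_2$ is quadratic in $(k,\zeta)$. The remainder satisfies
$$|L_3|\le C\delta\big(|\partial k|^2+\langle y\rangle^{-2}|k|^2\big),$$
so it contributes $o(D^2)$. A superscript $0$ will denote an expression with the limiting coefficients.

**The linear terms.** By (4.3), (4.6) and Lemma 5.1, the sum of $\int_PL_1$ and the last integral in (6.3) is $\int_{\Omega_D}j\,dx+o(D^2)$, where
$$j=\big(T(U)\cdot k+\lambda(U)\zeta\big)\det\partial_xU+8\mu\Big(\Phi(U)\frac\phi{\bar\phi}-\Phi\Big).$$
On $\Omega$ we have $\gamma=\phi^4\bar g$ and $\psi=1/\phi$. So $j$ is a function of $(x,\xi,\partial_x\xi,\eta)$ alone. Let $j_1$ and $j_2$ be its linear and quadratic Taylor terms.

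For arbitrary small $(\xi,\eta)$ compactly supported in $\Omega$, apply (6.1) with $\tilde g=(x+\xi)_*\bar g$ and $\tilde\psi(x+\xi)=1/(\bar\phi+\eta)$. At first order this gives $\int j_1\,dx=0$. Hence $j_1$ is a divergence:
$$j_1=\partial_b(\mathsf T^b_a\xi^a),$$
where $\mathsf T=O(|T|)$ is the coefficient of $\partial_x\xi$ in $j_1$.

For our actual $\xi$, the divergence theorem with (5.1) and (5.2) now gives $\int_{\Omega_D}j_1=o(D^2)$. The same bounds give, on $\Omega_D\setminus B_1$,
$$|j-j_1|\le o(1)\,\ell^4\big(|\xi|+\ell|\partial_x\xi|+\ell|\eta|\big)^2=o(D^2).$$
Therefore $D^{-2}\int_{\Omega_D}j\to\int_{B_1}j_2^0(\xi_\infty,\eta_\infty)$.

**The quadratic terms.** The form $L_2$ is $W\mathcal B_{\bar G}(\partial k)$ plus terms of the types $k\,\partial k$, $k\,\partial\zeta$ and $k\,k$. The coefficients of the first two types are $O(\langle y\rangle^{-1-q})$, and those of the third are $O(\langle y\rangle^{-2-2q})$. After division by $D^2$, the integrals of these lower-order terms converge by Lemma 5.3(a). The Hardy bound controls their tails.

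Over $B_1$, the principal term converges by Lemma 5.3(b). Outside $B_1$ it is uniformly positive on first derivatives of divergence-free tensors. Expand it there about $D\,\partial k_\infty$ and use weak convergence. This gives
$$\int_PL_2\ge D^2\int L_2^0(k_\infty,\zeta_\infty)+c\int_P|\partial k-D\,\partial k_\infty|^2-o(D^2).$$

Put
$$Q=\int_{\mathbb R^3}L_2^0(k_\infty,\zeta_\infty)+\int_{B_1}j_2^0(\xi_\infty,\eta_\infty).$$
By (3.1) and (6.3), we have proved
$$D^2Q+c\,\Theta+c\int_P|\partial k-D\,\partial k_\infty|^2\,dy\le o(D^2). \tag{6.4}$$

**Lemma 6.2.** *We have $\operatorname{tr}k_\infty=0$.*

*Proof.* By (6.4), $\Theta=O(D^2)$. Test (2.1) with $\chi F$, where $F\in C_c^\infty(\mathbb R^3)$, and subtract the corresponding identity for $\bar\gamma$. The curvature term is $O(D^2)$. The flux term is $O(D^2/\delta)$. The $\mathcal B$ terms contribute $O(D^2+\varepsilon D)$. All three are $o(D)$.

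Divide by $D$ and pass to the limit. The linearized scalar curvature $R_I'(\dot\gamma_\infty)=-\Delta\operatorname{tr}k_\infty$ then vanishes. Since $k_\infty\in L^6$, the claim follows. ∎

## 7. Positivity of the second variation

**Proposition 7.1.** *We have $Q\ge0$. If $Q=0$, then $k_\infty$, $\zeta_\infty$ and $\xi_\infty$ vanish.*

*Proof.* If $m=0$, then $Q=\int\mathcal B_I(\partial k_\infty)\ge c\|\partial k_\infty\|_2^2$, and we go directly to Step 4. So suppose $m>0$, and let $M=\{r\ge m/2\}$.

For a smooth tensor $p$ compactly supported in the interior of $M$, let $\mathcal H(p)$ be the coefficient of $t^2$ in
$$-\int V_mR_{g_m+tp}\,dv_{g_m+tp}.$$
The coefficient of $t$ vanishes by the static equations. Write $\|\cdot\|$ for the $\dot H^1$ norm. Write $\|\cdot\|_*$ for the norm dual to $\dot H^1(M)$, where no boundary condition is imposed. By integration by parts and Hardy's inequality, $\mathcal H$ and $p\mapsto R'_{g_m}(p)$ are continuous in these norms.

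*Step 1: we show that $Q=\mathcal H(p_\infty)$.* Choose $\tilde\xi\in C_c^\infty(\Omega)$ equal to $\xi_\infty$ on $B_2$, and put
$$p_\infty=\dot g_\infty+\mathcal L_{\tilde\xi}g_0.$$
By (5.4), $p_\infty=0$ on $B_2$. By (5.3) and Lemma 6.2, $R'_{g_0}(p_\infty)=0$.

Approximate $(k_\infty,\zeta_\infty)$ in $\dot H^1$ by smooth compactly supported pairs $(k',\zeta')$ that agree with it on $B_2$. Let $p$ be the corresponding tensor, and let $\eta'=-\phi_0^2(\zeta'+\tilde\xi\cdot\partial\psi_0)$. Put $U_t=x+t\tilde\xi$. Apply (6.1), for the limiting reference, to
$$\tilde g=(U_t)_*(g_0+tp),\qquad \tilde\psi\circ U_t=\frac1{\phi_0+t\eta'}.$$
This path has velocity $(k',\zeta')$, and $U_t^*\tilde g=g_0$ on $B_2$. So the terms containing $T^0$ and $\lambda^0$, together with the part of the last integral of (6.1) over $U_t(B_1)$, combine to $\int_{B_1}j^0$ plus a constant. The coefficient of $t^2$ in (6.1) is therefore
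$$0=\int L_2^0(k',\zeta')+\int_{B_1}j_2^0(\xi_\infty,\eta_\infty)-\mathcal H(p)+\langle R'_I(\dot\gamma),v_1\rangle+\langle R'_{g_0}(p),v_2\rangle.$$
Here $v_1$ and $v_2$ are the $t$-derivatives of the weights $W\omega-\Phi\tilde\psi$ and $(\Phi/\tilde\psi)\circ U_t$. They stay bounded in $\dot H^1$ along the approximation. The last two terms therefore tend to zero, which proves the claim.

*Step 2: the Penrose inequality gives*
$$\mathcal H(p)\ge-C\|p\|\,\|R'_{g_m}(p)\|_*. \tag{7.1}$$
Let $p$ be smooth and compactly supported in the interior of $M$, and let $g_t=g_m+tp$. Solve $8\Delta_{g_t}v_t=R_{g_t}v_t$ with $\partial_\nu v_t=0$ on $\partial K$ and $v_t\to1$ at infinity. Then $v_t=1+t\dot v+O(t^2)$, with $\|\dot v\|\le C\|R'_{g_m}(p)\|_*$.

Test the equation with $1-V_m$, and use $\partial_\nu V_m=1/(4m)$ on $\partial K$. This gives
$$\begin{aligned}16\pi\big(\mathfrak m(v_t^4g_t)-m\big)&=-\int\big(V_mR_{g_t}v_t+8\langle\nabla v_t,\nabla V_m\rangle\big)\,dv_{g_t}\\&=t^2\mathcal H(p)+\frac2m\int_{\partial K}(v_t-1)+O\big(t^2\|p\|\|\dot v\|\big)+O_p(t^3).\end{aligned}$$
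The metric $v_t^4g_t$ is scalar flat with minimal boundary. For small $t$, the other coordinate spheres have positive mean curvature, so the boundary is outer-minimizing. By (F1) and Jensen's inequality,
$$\mathfrak m(v_t^4g_t)\ge m\,[v_t^4]^{1/2}\ge m+2m\,[v_t-1].$$
Since $|\partial K|=16\pi m^2$, the boundary terms cancel, and (7.1) follows. By continuity it holds on the closure of this class of tensors. In particular, $Q=\mathcal H(p_\infty)\ge0$.

*Step 3: if $Q=0$, then $k_\infty=0$.* Apply (7.1) to $p_\infty+tp$ and let $t\to0$ from both sides. This gives $|\mathcal H(p_\infty,p)|\le C\|R'_{g_m}(p)\|_*$. By the Hahn–Banach theorem, there is $v\in\dot H^1(M)$ with
$$2\mathcal H(p_\infty,p)=\langle R'_{g_m}(p),v\rangle\quad\text{for all }p.$$
The gradient of $\int VR_g\,dv_g$ with respect to $g$ is $\nabla^2V-(\Delta V)g-V(\mathrm{Ric}-\frac12Rg)$. So this identity says that $(p_\infty,v)$ solves the linearized static equations on $\{r>m/2\}$. By diffeomorphism invariance, so does $(\dot g_\infty,\dot V)$, where $\dot V=v-\tilde\xi\cdot\partial V_m$.

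The tensor $k_\infty$ is trace free and divergence free. Modulo terms of order at most one in $(k_\infty,\zeta_\infty,\dot V)$, these equations and (5.3) therefore read
$$\Delta\zeta_\infty\equiv0,\qquad \Delta\dot V\equiv0,\qquad V_m\Delta k_\infty\equiv\text{a linear expression in }\partial^2\zeta_\infty,\ \partial^2\dot V.$$
This is a triangular elliptic system with analytic coefficients on $\{r>m/2\}$. Hence $k_\infty$ is analytic there.

The linearized Cotton tensor of $\dot\gamma_\infty=-k_\infty$ is a nonzero multiple of $\partial_a\Delta k_\infty^{bc}-\partial_b\Delta k_\infty^{ac}$. On $\Omega$, (5.4) shows that $\dot\gamma_\infty$ is the sum of a Lie derivative of $I$ and a function times $I$. So this tensor vanishes on $\Omega$, and by analyticity on all of $\mathbb R^3$. Taking its divergence gives $\Delta^2k_\infty=0$. Since $k_\infty\in L^6$, we conclude that $k_\infty=0$.

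*Step 4: if $k_\infty=0$, then $\xi_\infty$ and $\zeta_\infty$ vanish.* By (5.4), $\xi_\infty$ is a conformal Killing field on $\Omega$. Thus
$$\xi_\infty=X+\alpha x+2(b\cdot x)x-|x|^2b,$$
with $X$ Killing, $\alpha\in\mathbb R$ and $b\in\mathbb R^3$. Equation (5.4) also gives
$$\zeta_\infty=-\xi_\infty\cdot\partial\psi_0-\tfrac16\psi_0\operatorname{div}\xi_\infty\quad\text{on }\Omega.$$
Both sides are analytic outside $K$, so the identity holds on $\mathbb R^3$. Since $\zeta_\infty\in L^6$, we get first $b=0$ and then $\alpha=0$. So $\xi_\infty$ is Killing. It is also orthogonal to the Killing fields. Hence $\xi_\infty=0$ and $\zeta_\infty=0$. ∎

## 8. End of the proof of Theorem 1

By (6.4) and Proposition 7.1, $Q=0$ and the limits vanish. So $\Theta=o(D^2)$. Using also (4.3), we get
$$\int_{\{\rho\le2\delta\}}|\partial k|^2\,dy+\int_{\{\rho>\delta\}}(\mathcal E+|\nabla s|^2)\,dv=o(D^2). \tag{8.1}$$
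We now check each term of (4.1). The middle term is $o(D^2)$ by (8.1). The last term is $o(D^2)$ by Lemma 5.3(b), because $|\eta|\le C(|\xi|+|\zeta|)$. It remains to treat $D_0$.

On $\{\rho>\delta\}$ we have $\beta(\rho/\delta_0)\le2|Z|/\delta$. So (4.2) gives
$$|\partial Z|\le C|\partial z|+\frac{2\varepsilon}\delta\,\frac{|Z|}{\langle y\rangle}.$$
This is $o(D)$ in $L^2$, by (8.1) and Lemma 4.1.

On $\{\rho\le2\delta\}$, subtract the Dirac equations for $\mathsf s$ and $\bar{\mathsf s}$. This gives
$$|\mathbf q_a\partial_a(\mathsf s-\bar{\mathsf s})|\le C|\partial k|+C\delta|\partial Z|+C\varepsilon|Z|/\langle y\rangle,$$
which is $o(D)$ in $L^2$. Put $v=\chi(\mathsf s-\bar{\mathsf s})$. The cutoff error satisfies $|\partial\chi||\mathsf s-\bar{\mathsf s}|\le C|\partial z|$ and is supported in $\{\delta<\rho<2\delta\}$. So it is $o(D)$ in $L^2$ by (4.4). Integration by parts on the flat manifold $N_0$ now gives
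$$\|\partial v\|_2=\|\mathbf q_a\partial_av\|_2=o(D).$$

Together with (8.1), this shows that $D_0=o(D)$. So $D^2=o(D^2)$, a contradiction. Hence $D=0$ for some $i$, and Lemma 4.3 completes the proof. ∎

## 9. Proofs of the applications

**Proof of Theorem 2.** By [1] in case 1 and [2] in case 2, data close to $(\sigma_0,H_0)$ have a static vacuum extension $(\bar g,V)$ that is $C^{2,\alpha}_{-q}$-close to the model. It is constructed in a gauge in which the problem is an elliptic boundary value problem [2, 6]. For smooth data that are $C^{11}$-close, weighted Schauder estimates therefore show that it is smooth and satisfies (1.1).

In the model, the dilates of $\Sigma$ foliate $E$ and have mean curvature at least $c/r$. They remain mean convex for $\bar g$, so $\bar g$ is an outer-minimizing extension. By Theorem 1 it is the unique minimizer. ∎

**Proof of Theorem 3.** Let $n=1/|dr|_{\bar g}$, and consider
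$$g_u=\bar g+(u^2-1)n^2dr^2,\qquad u|_\Sigma=\bar H/H.$$
The coordinate spheres $S_r$ have mean curvature $\bar H/u$ in $g_u$. The condition $R_{g_u}=0$ reads
$$\bar H\,\partial_\nu u=u^2\Delta u+2u^2\langle\nabla\log n,\nabla u\rangle+(u-u^3)\Big(\kappa-\frac{\Delta n}n\Big),$$
where $\Delta$, $\nabla$ and the Gauss curvature $\kappa$ refer to $S_r$.

Let $\bar A$ be the second fundamental form of $S_r$ in $\bar g$. For small $\varepsilon_0$, the three quantities
$$\bar H,\qquad \kappa-\Delta n/n,\qquad \bar H\,\partial_\nu V+V\det\bar A$$
are positive, as they are in Schwarzschild. In the variable $\log r$ the equation is parabolic. The coefficient of $u-u^3$ is positive and equals $\frac12+O(r^{-q})$. ODE barriers keep $u$ between positive constants and give $|u-1|\le C/r$. Krylov–Safonov and Schauder estimates then give a global solution with $u-1\in C^2_{-1}$.

Thus $g_u$ is an extension of $(\sigma,H)$. It is foliated by mean-convex spheres, so it is outer-minimizing. The ADM formula gives
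$$\mathfrak m(g_u)=\mathfrak m(\bar g)+\lim_{r\to\infty}\frac1{8\pi}\int_{S_r}V\bar H(1-u^{-1}).$$
The monotonicity formula of Lu and Miao [22, §2] reads
$$\frac d{dr}\int_{S_r}V\bar H(1-u^{-1})=-\int_{S_r}n\,\frac{(u-1)^2}u\big(\bar H\,\partial_\nu V+V\det\bar A\big)\le0.$$
Hence $m_B(\sigma,H)\le\mathfrak m(g_u)\le\mathcal M(\bar g,V;H)$.

Now glue the compact manifold in (a) to any outer-minimizing extension. Then $\Sigma_h$ is outer-minimizing in the glued manifold. The Penrose inequality with corners [9, 24] gives $\sqrt{|\Sigma_h|/16\pi}\le m_B(\sigma,H)$.

For (b), take as reference the static extension of $(\sigma,H)$. Then $\bar H=H$, and Theorem 2 gives $\mathcal M=\mathfrak m(\bar g)=m_B(\sigma,H)$. ∎

**Proof of Corollary 4.** (a) After rescaling, the data of small geodesic spheres converge smoothly to those of the Euclidean unit sphere. By Theorem 2, their Bartnik mass is the ADM mass of their nearly Euclidean static extension. That mass has the stated expansion by [18, 29].

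(b) In harmonic coordinates, $\bar g-I$ and $V-1$ are $O(r^{-q})$, with the corresponding decay for all derivatives. After rescaling, the exterior of a large sphere therefore satisfies (1.1) with $m=0$. It is outer-minimizing, so Theorem 1 applies. ∎
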